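\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{corB}{COROLLARY B}
\newtheorem*{thmC}{THEOREM C}
\newtheorem*{thmD}{THEOREM D}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\SSS}{{\sf S}}
\newcommand{\LL}{{\rm L}}
\newcommand{\UU}{{\rm U}}
\newcommand{\MM}{{\rm M}}
\newcommand{\nor}{\trianglelefteq}

\begin{document}

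\title[Twisted group algebras with unique dimensions]{Twisted group algebras whose irreducible representations have unique dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Characters, Degrees, Projective representations, Groups of central type}
\subjclass[2020]{Primary 20C25; Secondary 20C15, 20C20}

\begin{abstract}
We prove that if the irreducible characters of a finite group over a fixed irreducible character of a normal subgroup have different degrees, then there is only one of them. We also prove the modular Howlett--Isaacs theorem in the remaining characteristic $5$, and we show that Humphreys' conjecture on characters of equal degree is false.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a normal subgroup of a finite group $G$ and let $\theta\in\Irr(N)$. When do the irreducible characters of $G$ that lie over $\theta$ all have different degrees? For $N=1$, this is a case of Brauer's Problem~1 on the structure of group algebras, and it happens only if $G=1$. (See \cite[Lemma~1]{BCH}; the proof rests on \cite{FS}, and so on the Classification of Finite Simple Groups.) Breuer, Calegari, Dolfi, Navarro and Tiep \cite{BCDNT} solved the corresponding problem for real representations. Related classifications appear in \cite{DNT,Lo,Ma}, and Moret\'o \cite{Mo} and Craven \cite{Cr} bounded $|G|$ in terms of the largest multiplicity of a character degree.

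A hypothesis on the set $\Irr(G|\theta)$ of characters over a single $\theta$ is much weaker. It says nothing about the degrees of the factor groups of $G/N$, and it holds trivially whenever $\theta$ is fully ramified in its inertia group $G_\theta$, that is, whenever $|\Irr(G|\theta)|=1$. A conjecture attributed to R.~J.~Higgs asserts that there are no other examples. Higgs \cite{Hi} dealt with the case of two characters. As far as we know, the conjecture was open even for solvable groups. We prove it in general.

\begin{thmA}
Let $G$ be a finite group, let $N\nor G$ and let $\theta\in\Irr(N)$. If the characters in $\Irr(G|\theta)$ have pairwise different degrees, then $|\Irr(G|\theta)|=1$. In particular, $G_\theta/N$ is solvable.
\end{thmA}

The last assertion follows from the first by the Howlett--Isaacs theorem \cite{HI}. In the language of Brauer's Problem~1, Theorem~A reads as follows.

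\begin{corB}
If a complex twisted group algebra of a finite group is a direct sum of pairwise non-isomorphic simple algebras, then it is simple.
\end{corB}

For instance, suppose as in \cite{BCDNT} that any two irreducible characters of $G$ with the same degree and Frobenius--Schur indicator are complex conjugate. Theorem~A shows that every $\theta$ that is not $G$-conjugate to $\bar\theta$ has a unique character of $G$ over it. In \cite[Lemma~2.2]{BCDNT} this is proved when $G/N$ has odd order and cyclic Sylow subgroups.

Our proof of Theorem~A uses the modular analogue of the Howlett--Isaacs theorem. Navarro, Sp\"ath and Tiep \cite{NST} proved this analogue for $p\ne5$. We settle the case $p=5$, where the difficulty comes from the sixfold cover of $\AAA_6$, and we include a short proof that covers all primes.

\begin{thmC}
Let $p$ be any prime, let $N$ be a normal subgroup of a finite group $G$, and let $\theta$ be an irreducible $p$-Brauer character of $N$. If only one irreducible $p$-Brauer character of $G$ lies over $\theta$, then $G_\theta/N$ is solvable.
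\end{thmC}

At the opposite extreme from Theorem~A, J.~F.~Humphreys conjectured that $G/N$ is solvable if $\theta$ is $G$-invariant and all the characters in $\Irr(G|\theta)$ have the \emph{same} degree (see \cite{Hi} and \cite[Conjecture~11.1]{N2}). This fails for an elementary reason, which we have not seen recorded.

\begin{thmD}
For every finite group $H$ there are a finite group $G$, a central subgroup $Z$ of $G$ and $\lambda\in\Irr(Z)$ such that $H$ is a factor group of $G/Z$ and all the characters in $\Irr(G|\lambda)$ have degree $|H|$.
\end{thmD}

Theorems A and C depend on the Classification. We use \cite{ATLAS,GLS} for standard data on simple groups. No new machine computation is needed.

\section{Twisted group algebras}

All groups other than the central extensions $\widetilde H$ below are finite. Let $\alpha$ be a $2$-cocycle of $G$ with values in $\CC^\times$, and let $\CC^\alpha G$ be the twisted group algebra, with basis $\{u_g\}$ and $u_gu_h=\alpha(g,h)u_{gh}$. We write $\Irr(G,\alpha)$ for the set of its irreducible characters, and we denote the restrictions of $\alpha$ again by $\alpha$. For $H\le G$, the non-zero multiples of the $u_h$ with $h\in H$ form a central extension $\widetilde H$ of $H$. A general reference is \cite{K}.

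An element $x\in G$ is \emph{regular} if $u_x$ commutes with $u_y$ for all $y\in{\bf C}_G(x)$. The center of $\CC^\alpha G$ has a basis of twisted class sums, one for each regular class, and every character vanishes at $u_x$ if $x$ is not regular.

Given a set of primes $\pi$, we say that $(G,\alpha)$ is \emph{$\pi$-nondegenerate} if $1$ is the only regular $\pi$-element of $G$. This depends only on the $\pi$-part of the cohomology class of $\alpha$. If $1$ is the only regular element, we say that $(G,\alpha)$ is \emph{nondegenerate}. This means that $\CC^\alpha G$ is simple. In that case $|G|$ is a square, and $G$ is not a non-trivial cyclic group.

Let $M\nor G$. Then $G$ acts on $\Irr(M,\alpha)$. If $\phi\in\Irr(M,\alpha)$ has stabilizer $G_\phi$ and central idempotent $e_\phi$, then
\begin{equation}\label{cliff}
e_\phi\CC^\alpha G_\phi=e_\phi\CC^\alpha M\otimes\Lambda_\phi ,
\end{equation}
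where $\Lambda_\phi$ is the centralizer of the first factor. With its natural grading by $G_\phi/M$, the algebra $\Lambda_\phi$ is a twisted group algebra $\CC^{\alpha_\phi}(G_\phi/M)$. The cocycle $\alpha_\phi$ is compatible with restriction to subgroups containing $M$. If $\phi(1)=1$, then its inflation to $G_\phi$ is cohomologous to $\alpha$.

\begin{lem}\label{clifford}
Let $M\nor G$ and $\phi\in\Irr(M,\alpha)$.
\begin{enumerate}[\rm(a)]
\item The members of $\Irr(G,\alpha)$ over $\phi$ are in bijection with the $\eta\in\Irr(G_\phi/M,\alpha_\phi)$, and have degrees $|G:G_\phi|\,\phi(1)\eta(1)$.
\item The number of $G$-orbits on $\Irr(M,\alpha)$ is the number of regular classes of $G$ contained in $M$.
\item If $xM$ is regular in $G_\phi/M$ for $\alpha_\phi$, then $xM$ contains a regular element of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is \eqref{cliff} together with the Clifford correspondence. Both numbers in (b) equal the dimension of ${\bf Z}(\CC^\alpha G)\cap\CC^\alpha M$. For (c), let $z\in{\bf Z}(\Lambda_\phi)$ be the class sum of $xM$, and let $z'$ be the sum of the conjugates of $z$ under a transversal for $G_\phi$ in $G$. Then $z'$ is central in $\CC^\alpha G$, it is supported on the conjugates of the coset $xM$, and $e_\phi z'=z\ne0$.
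\end{proof}

\begin{lem}\label{reduce}
Let $M\nor G$.
\begin{enumerate}[\rm(a)]
\item Suppose that $M$ is a $\pi$-group and $(G,\alpha)$ is $\pi$-nondegenerate. Then $G$ is transitive on $\Irr(M,\alpha)$, and each $(G_\phi/M,\alpha_\phi)$ is $\pi$-nondegenerate.
\item Suppose that $M$ is a $\pi'$-group. Then the $\pi$-part of the class of $\alpha$ is inflated from a cocycle $\bar\alpha$ of $G/M$. For $M\le H\le G$, the pair $(H,\alpha)$ is $\pi$-nondegenerate if and only if $(H/M,\bar\alpha)$ is.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma~\ref{clifford}(b) and (c). In (b), inflation is an isomorphism on the $\pi$-parts of the cohomology groups. Every $\pi$-element of $H/M$ lifts to a $\pi$-element $x$ of $H$, and ${\bf C}_{H/M}(xM)={\bf C}_H(x)M/M$ by coprimeness.
\end{proof}

The next argument goes back to DeMeyer and Janusz \cite{DJ}.

\begin{lem}\label{sylow}
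Let $P$ be a Sylow $r$-subgroup of $G$. If $(G,\alpha)$ is $r$-nondegenerate, then $(P,\alpha)$ is nondegenerate.
\end{lem}

\begin{proof}
The squares of the degrees add up to $|G|$, so some $\chi\in\Irr(G,\alpha)$ has $\chi(1)_r^2\le|P|$. Let $\psi\in\Irr(P,\alpha)$. Since $\chi$ vanishes on the non-trivial elements of $P$, the multiplicity of $\psi$ in $\chi_P$ is $\chi(1)\psi(1)/|P|$. This is an integer, so $\psi(1)^2\ge|P|$.
\end{proof}

An \emph{affine space} over $\FF_p$ is a set $\Omega$ on which a finite $\FF_p$-vector space $V$ of \emph{translations} acts regularly. A group acting affinely on $\Omega$ acts linearly on $V$. A $p'$-group acting affinely has a fixed point, namely the barycenter of any orbit.

\begin{lem}\label{minimal}
Let $M$ be a minimal normal subgroup of $G$.
\begin{enumerate}[\rm(a)]
\item If $M$ is a $p$-group, then either $|\Irr(M,\alpha)|=1$, or $\Irr(M,\alpha)$ consists of characters of degree $1$ and is an affine space over $\FF_p$. In the second case $G$ acts affinely, and it acts irreducibly on the translations.
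\item If $S$ is a non-abelian simple factor of $M$, then the derived subgroup $\widehat S$ of $\widetilde S$ is a finite quasisimple group, and $|{\bf Z}(\widehat S)|$ is the order of the class of $\alpha$ on $S$. Every element of $S$ of order prime to $|{\bf Z}(\widehat S)|$ is regular in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), the commutator $[u_x,u_y]$ is a $G$-invariant alternating form on $M$, so it is non-singular or trivial. If it is non-singular, then $\CC^\alpha M$ is simple. If it is trivial, then $\CC^\alpha M$ is commutative and $\Irr(M)$ acts regularly on $\Irr(M,\alpha)$ by multiplication. The first sentence of (b) is standard. If $1\ne x\in S$ has order prime to $|{\bf Z}(\widehat S)|$, then $x$ has a unique lift of the same order in $\widehat S$, and ${\bf C}_G(x)$ fixes this lift.
\end{proof}

Theorem~D comes from a product of affine spaces of different characteristics.

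\begin{proof}[Proof of Theorem~D]
Let $C$ be a cyclic group whose order is the product of the primes dividing $|H|$, and let $G=C\wr H$ be the regular wreath product, with base group $B$. Let $Z\cong C$ be the diagonal subgroup of $B$, and let $\lambda\in\Irr(Z)$ be faithful. A character $\mu=(\mu_h)_{h\in H}$ of $B$ lies over $\lambda$ if and only if $\prod_h\mu_h=\lambda$. If such a $\mu$ were fixed by an element of $H$ of prime order $r$, then $\lambda$ would be an $r$-th power in $\Irr(C)$, which it is not. Hence $\mu^G$ is irreducible of degree $|H|$. Every character in $\Irr(G|\lambda)$ has this form.
\end{proof}

\section{Solvable groups}

We say that $(G,\alpha)$ satisfies \emph{Hypothesis U} if the characters in $\Irr(G,\alpha)$ have pairwise different degrees. By Lemma~\ref{clifford}(a), this hypothesis passes to every $(G_\phi/M,\alpha_\phi)$. Also, if $(G_\phi/M,\alpha_\phi)$ is nondegenerate, then the unique $\chi\in\Irr(G,\alpha)$ over $\phi$ satisfies
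\begin{equation}\label{degree}
\chi(1)^2=|G:M|\,|G:G_\phi|\,\phi(1)^2 .
\end{equation}
So we need to control orbit lengths, and we do this by working in positive characteristic. The next proof was suggested by Brandt's bound \cite{Br} for the self-extensions of the simple modules of a block in terms of its center.

\begin{lem}\label{linear}
Let $G$ be solvable and let $V$ be an irreducible $\FF_pG$-module. If $(G_v,\alpha)$ is $p'$-nondegenerate for every $v\in V$, then $G$ acts trivially on $V$.
\end{lem}

\begin{proof}
We may assume that the values of $\alpha$ are $p'$-roots of unity, and view them in $k=\overline{\FF}_p$. The number of simple $k^\alpha G$-modules is the number of regular classes of $p'$-elements \cite{K}. Taking $v=0$, we see that there is a unique simple module $W$. Write $\rho(g)$ for the action of $u_g$ on $W$.

The module induced from a one-dimensional module for a Sylow $p$-subgroup has dimension prime to $p$, so $p\nmid\dim W$. Let $H$ be a Hall $p'$-subgroup of $G$. In a $p$-solvable group, an irreducible Brauer character of $p'$-degree restricts irreducibly to a Hall $p'$-subgroup \cite[Theorem~10.9]{N1}. Applying this to a finite central extension of $G$, we find that $\rho(H)$ spans $\End_k(W)$.

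The $k^\alpha G$-module $V\otimes_{\FF_p}W$ has a simple quotient, which must be $W$. This gives a non-zero $\FF_p$-linear map $f:V\to\End_k(W)$ with
\[
f(yv)=\rho(y)f(v)\rho(y)^{-1}\qquad(y\in G,\ v\in V).
\]
Let $g\ne1$ be a $p'$-element. We claim that $\tr(f(v)\rho(g))=0$ for all $v\in V$. For $v=gw-w$ this is clear from the displayed formula. If $gv=v$, then $g$ is not regular in $G_v$. So for some $y\in G_v$, conjugation by $\rho(y)$ fixes $f(v)$ and multiplies $\rho(g)$ by a scalar different from $1$, and again the trace is $0$. Since $V={\bf C}_V(g)\oplus[V,g]$, the claim follows. Also $\tr\rho(g)=0$, as $g$ is not regular in $G$.

Now let $c=\tr f(v)/\dim W$. We have shown that $\tr((f(v)-c)\rho(h))=0$ for all $h\in H$. Hence $f(v)=c$ is a scalar, and so $f(yv)=f(v)$ for all $y$ and $v$. As $V$ is irreducible, $f$ is injective, and the result follows.
\end{proof}

\begin{prop}\label{affine}
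Let the solvable group $G$ act affinely on an affine space $\Omega$ over $\FF_p$. If $(G_v,\alpha)$ is $p'$-nondegenerate for every $v\in\Omega$, then the length of every $G$-orbit on $\Omega$ is a power of $p$.
\end{prop}

\begin{proof}
We use induction on $|G|+|\Omega|$. Let $V$ be the space of translations. We may assume that $V\neq0$ and $G\ne1$.

Suppose that $V$ has a proper non-zero submodule $U$, and let $\Gamma\in\Omega/U$. Every $p'$-element of the stabilizer $G_\Gamma$ fixes a point of $\Gamma$, so $(G_\Gamma,\alpha)$ is $p'$-nondegenerate. We may therefore apply induction to $G$ acting on $\Omega/U$ and to $G_\Gamma$ acting on $\Gamma$. Thus $|G:G_\Gamma|$ and $|G_\Gamma:G_v|$ are powers of $p$ for $v\in\Gamma$.

So assume that $V$ is irreducible, and let $M$ be a minimal normal subgroup of $G$. If $M$ is a $p$-group, then it centralizes $V$ and acts on $\Omega$ through a submodule of translations. Either $M$ is transitive and we are done, or $M$ acts trivially and we pass to $G/M$ by Lemma~\ref{reduce}(b).

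Suppose that $M$ is a $p'$-group. If ${\bf C}_V(M)=0$, then $M$ has a unique fixed point in $\Omega$. This point is fixed by $G$, so $\Omega\cong V$ as $G$-sets, contrary to Lemma~\ref{linear}. Hence $M$ centralizes $V$ and acts trivially on $\Omega$. Let $\phi\in\Irr(M,\alpha)$. By Lemma~\ref{reduce}(a), every $G_v$ is transitive on $\Irr(M,\alpha)$, so $G=G_\phi G_v$. Thus $G_\phi/M$ has the same orbits on $\Omega$ as $G$. By the same lemma, its point stabilizers are $p'$-nondegenerate for $\alpha_\phi$, and induction applies.
\end{proof}

\begin{thm}\label{solvable}
If $G$ is solvable and $(G,\alpha)$ satisfies Hypothesis U, then $(G,\alpha)$ is nondegenerate.
\end{thm}

\begin{proof}
We may assume that $G\ne1$. Let $M$ be a minimal normal subgroup, say a $p$-group, and let $\Omega=\Irr(M,\alpha)$. By induction on $|G|$, every $(G_\phi/M,\alpha_\phi)$ is nondegenerate. So it suffices to show that $G$ is transitive on $\Omega$. We may assume that we are in the second case of Lemma~\ref{minimal}(a). Then every $(G_\phi,\alpha)$ is $p'$-nondegenerate by Lemma~\ref{reduce}(b). The orbit lengths of $G$ on $\Omega$ are powers of $p$ by Proposition~\ref{affine}, and they are pairwise different by \eqref{degree}. Their sum is a power of $p$, so there is only one orbit.
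\end{proof}

\section{Algebras with one simple module}

In this section we prove Theorem~C. We use Guralnick's theorem \cite{Gu}: if a non-abelian simple group $S$ has a proper subgroup $H$ of prime power index $r^a$, then one of the following holds.
\begin{enumerate}[(i)]
\item $S=\AAA_n$, $H\cong\AAA_{n-1}$ and $n=r^a$.
\item $S=\LL_n(q)$ and $(q^n-1)/(q-1)=r^a$.
\item $(S,r^a)$ is $(\LL_2(11),11)$, $(\MM_{11},11)$, $(\MM_{23},23)$ or $(\UU_4(2),27)$.
\end{enumerate}
For solvable point stabilizers, the next lemma should be compared with Byott's work \cite{By}.

\begin{lem}\label{transitive}
Let $r$ be an odd prime. Suppose that $G$ acts affinely and transitively on an affine space $\Omega$ over $\FF_r$, and irreducibly on its space $V$ of translations. Then $G$ and a point stabilizer have the same non-abelian composition factors.
\end{lem}

\begin{proof}
We may assume that $G$ is faithful on $\Omega$. If $G$ contains a non-trivial translation, then $G=V\rtimes G_v$ and we are done. Assume that it does not, so that $G$ is faithful on $V$.

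Let $1\ne K\nor G$. Then ${\bf C}_V(K)=0$. A fixed point of $K$ in $\Omega$ would be unique, and hence fixed by $G$. So there is none, and $H^1(K,V)\ne0$. By Clifford's theorem, $H^1(K,U)\neq0$ for every irreducible constituent $U$ of $V_K$. By the K\"unneth formula, an irreducible module for a direct product on which two factors act non-trivially has no first cohomology. It follows that $G$ has a unique minimal normal subgroup $K$, that $K\cong S^t$ with $S$ non-abelian simple, and that exactly one simple factor acts non-trivially on each constituent of $V_K$.

Let $d$ be the least dimension of a non-trivial irreducible $\FF_rS$-module. As $|V|$ divides $|G|$,
\[
r^{dt}\le|V|\le|\Aut(S)|_r^{\,t}\,(t!)_r<\bigl(r\,|\Aut(S)|_r\bigr)^t .
\]
Hence $r^d\le|\Aut(S)|_r$. A simple factor of $K$ is subnormal in $G$, so its orbits on $\Omega$ have $r$-power length. Thus $(S,r)$ is in Guralnick's list.

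If $S$ is $\AAA_n$ with $n\ge9$, $\LL_2(8)$ or $\UU_4(2)$, then $d$ is at least $n-2$, $7$ or $5$, respectively (see \cite[\S5.3, \S5.4]{KL}), while $\log_r|\Aut(S)|_r$ is $(n-1)/(r-1)$, $3$ or $4$. In the other cases, a Sylow $r$-subgroup of $\Aut(S)$ is cyclic and lies in $S$. (In case (ii), this is because $r$ is a Zsigmondy prime for $(q_0,nf)$, where $q=q_0^f$ and $q_0$ is prime.) If this subgroup has order $r^b$, then $d>r^{b-1}\ge b$. In all cases we have a contradiction.
\end{proof}

We write $\Mult(S)$ for the Schur multiplier of $S$.

\begin{lem}\label{rsolvable}
Let $r$ be an odd prime that divides $|\Mult(S)|$ for no non-abelian composition factor $S$ of $G$. If $(G,\alpha)$ is $r$-nondegenerate, then $G$ is $r$-solvable.
\end{lem}

\begin{proof}
We use induction on $|G|$. Let $M$ be a minimal normal subgroup. By Lemma~\ref{minimal}(b), $M$ is an $r'$-group or an $r$-group. In the first case, apply Lemma~\ref{reduce}(b). In the second, $G_\phi$ is $r$-solvable for $\phi\in\Irr(M,\alpha)$ by Lemma~\ref{reduce}(a). By Lemmas~\ref{minimal}(a) and~\ref{transitive}, so is $G$.
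\end{proof}

\begin{lem}\label{twoprimes}
Let $\widehat S$ be quasisimple with center $Z$, and let $S=\widehat S/Z$. Unless $S=\AAA_6$ and $|Z|=6$, at least two prime divisors of $|S|$ do not divide $|Z|$.
\end{lem}

\begin{proof}
By Burnside's theorem we may assume that $|Z|$ has two prime divisors. If $S$ is $\LL_n(q)$ or $\UU_n(q)$ with $n\ge6$ and $q\ge5$, take the defining characteristic and a Zsigmondy prime of largest exponent. In the remaining cases with $S\ne\AAA_6$, the list of multipliers \cite[\S6.1]{GLS} shows that $Z$ is a $\{2,3\}$-group and that $35$ divides $|S|$.
\end{proof}

We need the following facts on $\widehat S=6.\AAA_6$ from \cite{ATLAS}. Over a faithful character of the center there are four irreducible characters, of degrees $6,6,12,12$. The automorphisms that centralize the center form the group $\MM_{10}$, and the elements of $\MM_{10}\smallsetminus\AAA_6$ interchange the two characters of degree $6$. This coset contains an element $a$ of order $8$. If $x\in\widehat S$ is a $2$-element that lifts $a^2\in\AAA_6$, then the two characters of degree $6$ take the values $\sqrt2$ and $-\sqrt2$ on $x$. Since $a$ fixes $x$ modulo the center, it follows that
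\begin{equation}\label{sign}
a(x)=-x ,
\end{equation}
where $-1$ is the central involution.

\begin{prop}\label{A6}
Suppose that $M=S_1\times\dots\times S_t$ is a minimal normal subgroup of $G$, and that $\widehat S_i\cong6.\AAA_6$. Then $(G,\alpha)$ is not $2$-nondegenerate.
\end{prop}

\begin{proof}
Assume that it is, and let $P$ be a Sylow $2$-subgroup of $G$. By Lemma~\ref{sylow}, $(P,\alpha)$ is nondegenerate. We use only this, and we replace $G$ by $MP$. Since $S_i$ is perfect, $\widetilde S_i$ commutes with $u_g$ for all $g\in{\bf C}_G(S_i)$. In particular, $\CC^\alpha M$ is the tensor product of the $\CC^\alpha S_i$.

\smallskip
{\bf (I)} Let $\Omega$ be the set of the $2^t$ characters $\delta_1\times\dots\times\delta_t\in\Irr(M,\alpha)$ with all $\delta_i(1)=6$. By the values quoted above, their restrictions to $P\cap M$ are linearly independent. The sum over any $G$-orbit vanishes on the non-trivial elements of $P\cap M$, since these are not regular. Hence $G$ is transitive on $\Omega$.

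Fix $\phi=\delta_1\times\dots\times\delta_t\in\Omega$ and let $Q=G_\phi/M$. Then $|P|=16^t|Q|$, so every degree in $\Irr(G,\alpha)$ is divisible by $4^t\sqrt{|Q|}$. The degrees over $\phi$ are $12^t\eta(1)$ with $\eta\in\Irr(Q,\alpha_\phi)$. Thus $\sqrt{|Q|}$ divides $\eta(1)$, and $\Lambda=\Lambda_\phi$ is a full matrix algebra. Its homogeneous elements of non-trivial degree have trace $0$.

\smallskip
{\bf (II)} Let $\phi'=\delta_1'\times\delta_2\times\dots\times\delta_t$ be the member of $\Omega$ that differs from $\phi$ only in the first factor. Let $e_i$ and $e_1'$ be the central idempotents of $\delta_i$ and $\delta_1'$. The group $K=G_\phi\cap G_{\phi'}$ normalizes $S_1$ and fixes $\delta_1$, so it induces inner automorphisms on $S_1$. Thus $K=S_1\times C$ with $C={\bf C}_K(S_1)$, and $\CC^\alpha K=\CC^\alpha S_1\otimes\CC^\alpha C$. Let $\Lambda_0$ be the centralizer of $\CC^\alpha(S_2\cdots S_t)$ in $e_2\cdots e_t\,\CC^\alpha C$. It is a twisted group algebra of $K/M$.

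By transitivity, there is $g\in G$ with $u_ge_\phi u_g^{-1}=e_{\phi'}$. For any such $g$ we have two unital embeddings of $\Lambda_0$ in $\Lambda$,
\[
j(w)=e_1w\qquad\text{and}\qquad j_g(w)=u_g^{-1}e_1'w\,u_g ,
\]
and $j_g$ depends only on $gM$. Both send homogeneous elements of non-trivial degree to homogeneous elements of non-trivial degree. So they are representations of $\Lambda_0$ with the same character, and $j_g(w)=T^{-1}j(w)T$ for some unit $T\in\Lambda$ and all $w\in\Lambda_0$.

If we replace $g$ by $gy$ with $y\in G_\phi$, then by \eqref{cliff} we can replace $T$ by $Tw_y$, where $w_y\in\Lambda$ is a homogeneous unit of degree $yM$. The $w_y$ span $\Lambda$, so we may choose $g$ with $\tr T\ne0$. We shall find a unit $w\in\Lambda_0$ with $j_g(w)=-j(w)$. Then $j(w)$ conjugates $T$ to $-T$, which is a contradiction.

\smallskip
{\bf (III)} Number the factors so that $S_1,\dots,S_n$ is an orbit of $\langle g\rangle$, with $gS_ig^{-1}=S_{i+1}$ for $i<n$. As $g$ sends $\phi$ to $\phi'$, it fixes $\delta_{n+1}\times\dots\times\delta_t$, and $g^n$ sends $\delta_1$ to $\delta_1'$. After multiplying $g$ by an element of $S_1$, we may assume that $g^n$ induces on $\widehat S_1$ the automorphism $a$ of \eqref{sign}.

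Put $u=u_g$, let $x_1\in\widehat S_1$ be the element $x$ of \eqref{sign}, and let $x_{i+1}=ux_iu^{-1}$. Then $x_{n+1}=-x_1$, and $u^{2n}$ acts on $\widehat S_i$ as $x_i$ does for $i\le n$. Hence
\[
z=(x_1\cdots x_n)^{-1}u^{2n}
\]
centralizes $\widehat S_1,\dots,\widehat S_n$, and $u^{-1}zu=-z$. Conjugation by $u$ is an automorphism of the matrix algebra $e_{n+1}\cdots e_t\,\CC^\alpha(S_{n+1}\cdots S_t)$. It is induced by a unit $b$ of that algebra, and so $b$ commutes with $u$. (If $n=t$, take $b=1$.) Let
\[
w=e_2\cdots e_n\,b^{-2n}z .
\]
The image of $z$ in $G$ lies in $C$, and $w$ centralizes $\CC^\alpha M$. So $w$ is a unit of $\Lambda_0$. Finally,
\[
j_g(w)=u^{-1}e_{\phi'}\,b^{-2n}z\,u=-e_\phi\,b^{-2n}z=-j(w),
\]
as required.
\end{proof}

\begin{thm}\label{modular}
Let $p$ be a prime. If $(G,\alpha)$ is $p'$-nondegenerate, then $G$ is solvable.
\end{thm}

\begin{proof}
Let $G$ be a counterexample of least order, and let $M$ be a minimal normal subgroup. By Lemma~\ref{reduce}(b), $M$ is not a $p$-group. If $M$ is non-abelian with simple factor $S$, then every prime divisor of $|S|$ other than $p$ divides $|{\bf Z}(\widehat S)|$, by Lemma~\ref{minimal}(b). So $\widehat S=6.\AAA_6$ and $p=5$ by Lemma~\ref{twoprimes}. This contradicts Proposition~\ref{A6}.

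Thus $M$ is an $\ell$-group for a prime $\ell\ne p$. By Lemma~\ref{reduce}(a) and minimality, $G$ is transitive on $\Irr(M,\alpha)$ with solvable point stabilizers. By Lemmas~\ref{minimal}(a) and~\ref{transitive}, $\ell=2$. So $G$, and hence each of its composition factors, has a solvable subgroup of $2$-power index. By Guralnick's theorem, each non-abelian composition factor is $\LL_2(q)$ for a Mersenne prime $q$, and its multiplier has order $2$. Choose an odd prime $r\ne p$ that divides the order of one of these factors. Lemma~\ref{rsolvable} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~C]
By Clifford theory, the irreducible Brauer characters over $\theta$ correspond to the simple modules of a twisted group algebra of $G_\theta/N$ over $\overline{\FF}_p$. Lift its cocycle to a cocycle $\alpha$ with values in the complex $p'$-roots of unity. If there is only one simple module, then $(G_\theta/N,\alpha)$ is $p'$-nondegenerate, and Theorem~\ref{modular} applies.
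\end{proof}

\section{Almost simple groups}

We begin with a rationality argument in the spirit of \cite{FS}. Let
\begin{align*}
\mathcal L=\{&\LL_2(7),\ \LL_2(8),\ \LL_3(4),\ \UU_3(3),\ \UU_3(4),\ \UU_3(5),\ \UU_3(8),\ \UU_4(2),\ \UU_4(3),\ \UU_5(2),\\
&\UU_6(2),\ {\rm S}_4(4),\ {\rm S}_6(2),\ {\rm O}_8^+(2),\ {\rm Sz}(8),\ {\rm G}_2(3),\ {\rm G}_2(4),\ {}^3{\rm D}_4(2),\ {}^2{\rm F}_4(2)',\ {\rm F}_4(2)\}.
\end{align*}

\begin{lem}\label{list}
Let $S$ be a non-abelian simple group. Suppose that every $x\in S$ of order prime to $|\Mult(S)|$ is $\Aut(S)$-conjugate to all the generators of $\langle x\rangle$. Then $S$ is alternating, sporadic or in $\mathcal L$.
\end{lem}

\begin{proof}
Let $S$ be of Lie type over $\FF_q$, where $q=p^f$. (For the Suzuki and Ree groups, $f$ is odd.) Let $e$ be the largest even integer such that the cyclotomic polynomial $\Phi_e(q)$ occurs in the order formula of $S$. We use Feit's theorem on large Zsigmondy primes \cite{F}. It shows that unless
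\begin{equation}\label{feit}
ef=2,\quad\text{or}\quad(p,ef)\in\{(2,4),(2,6),(2,10),(2,12),(2,18),(3,4),(3,6),(5,6)\},
\end{equation}
there is a prime $r$ modulo which $p$ has order $ef$, and such that $m=(p^{ef}-1)_r$ satisfies $\varphi(m)>ef$. Here $\varphi$ is Euler's function. This prime does not divide $|\Mult(S)|$.

\smallskip
(a) Suppose that $S$ is classical, and not ${\rm S}_4(2^f)$. Let $r\ne p$ be any odd prime that divides $|S|$ but not $|\Mult(S)|$. Let $i$ be the order of $q$ modulo $r$, and let $m=(q^i-1)_r$. There is an element $x$ of order $m$ whose eigenvalues different from $1$ on the natural module are all of the form $\zeta^{\pm q^j}$, for a single $\zeta$ of order $m$. An automorphism of $S$ raises the eigenvalues to a power $\pm p^j$. Triality causes no exception: if $i\in\{3,6\}$, then $x$ has the same eigenvalues on the three $8$-dimensional modules, and otherwise we can take $x$ to have the eigenvalue $1$ on only one of them. Therefore
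\begin{equation}\label{units}
(\ZZ/m\ZZ)^\times=\langle p,-1\rangle .
\end{equation}
For Feit's prime, the right side has order $ef$. So \eqref{feit} holds.

If $ef=2$, then $S$ is $\LL_2(p)$ or $\LL_3(p)$. For $\LL_2(p)$, \eqref{units} shows that the odd part of $p^2-1$ is $3$, so $p\le7$. For $\LL_3(p)$, it shows that $(p^2+p+1)/\gcd(3,p-1)=7$, so $p=2$.

Only finitely many groups remain. Condition \eqref{units} fails if $p=2$ and $r\in\{17,31,73\}$, if $p=3$ and $r=13$, and if $p=5$ and $r\in\{13,31\}$. By the order formulas, this leaves alternating groups, groups in $\mathcal L$, and the groups $\LL_2(64)$ and $\UU_4(8)$. For the last two, the argument for \eqref{units} applies with $m=65$ and gives a contradiction.

\smallskip
(b) If $S$ is ${\rm S}_4(2^f)$, ${\rm G}_2(3^f)$ or ${\rm F}_4(2^f)$, then $\Aut(S)$ induces at most $2ef$ automorphisms on a cyclic maximal torus of order $\Phi_e(q)$. The inequality $\varphi(\Phi_e(q))\le2ef$ leaves ${\rm S}_4(4)$, ${\rm G}_2(3)$ and ${\rm F}_4(2)$.

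In the other exceptional groups, Feit's prime has a cyclic Sylow subgroup $R$ of order $m$. The relative Weyl group and the field automorphisms together induce at most $ef$ automorphisms on $R$. For ${\rm E}_6(q)$, a graph automorphism centralizes $R$, which lies in ${\rm F}_4(q)$. So \eqref{feit} holds again. Outside $\mathcal L$, this leaves ${\rm G}_2(5)$, ${\rm G}_2(8)$, ${\rm E}_6(2)$, ${}^2{\rm E}_6(2)$ and ${\rm E}_7(2)$. These groups have Sylow subgroups of orders $31$, $73$, $73$, $17$ and $73$, on which $\Aut(S)$ induces only $6$, $18$, $18$, $8$ and $18$ automorphisms, respectively.
\end{proof}

\begin{thm}\label{almostsimple}
Let $\widehat S\ne6.\AAA_6$ be quasisimple with center $Z$, let $S=\widehat S/Z$, let $\lambda\in\Irr(Z)$ be faithful, and let $\Delta=\Irr(\widehat S|\lambda)$. Let $S\le A\le\Aut(\widehat S)$, where $A$ centralizes $Z$, and let $X=A/S$. Assume that
\begin{itemize}
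\item[$(*)$] every degree-preserving permutation of $\Delta$ that commutes with $X$ stabilizes each $X$-orbit.
\end{itemize}
Then the following hold.
\begin{enumerate}[\rm(a)]
\item $X$ has at least three orbits on $\Delta$, and two of them are isomorphic as $X$-sets.
\item For some $\delta\in\Delta$ the stabilizer $X_\delta$ has no nondegenerate cocycle, unless $A=\MM_{10}$ and $|Z|=2$.
\end{enumerate}
\end{thm}

\begin{proof}
{\bf (I)} The $X$-orbit sums on $\Delta$ form a basis of the space $\mathcal F$ of $A$-invariant functions $\xi$ on $\widehat S$ such that $\xi(zg)=\lambda(z)\xi(g)$ for $z\in Z$. Let $x\in\widehat S$ have order $m$ prime to $|Z|$. There is $\xi_x\in\mathcal F$ with $\xi_x(x)=1$ that is supported on the $A$-conjugates of the coset $xZ$. By Lemma~\ref{twoprimes}, there are such $x$ of three different orders. So $X$ has at least three orbits.

Given $j$ prime to $m$, choose a Galois automorphism that fixes $\lambda$ and raises the $m$-th roots of unity to the $j$-th power. By $(*)$ it fixes every orbit sum. Hence $\xi(x^j)=\xi(x)$ for all $\xi\in\mathcal F$. Taking $\xi=\xi_x$, we obtain:
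\begin{itemize}
\item[(R)] Every element of $S$ of order prime to $|Z|$ is $A$-conjugate to all the generators of the cyclic group that it generates.
\end{itemize}
So $S$ is as in Lemma~\ref{list}. Note also that by $(*)$ no two $X$-fixed members of $\Delta$ have the same degree.

\smallskip
{\bf (II)} We show that $X\ne1$. Suppose that $X=1$. If $S=\AAA_n$ and $|Z|\le2$, then $\Delta$ contains two characters that are conjugate under $\SSS_n$. They come from a self-conjugate partition if $Z=1$, and from the spin character labeled by one of $(n)$ and $(n-1,1)$ if $|Z|=2$. For ${\rm S}_6(2)$, $2.{\rm S}_6(2)$, ${\rm O}_8^+(2)$ and $2.{\rm O}_8^+(2)$, the degrees $21$, $64$, $35$ and $224$, respectively, are repeated in $\Delta$. In all other cases, (R) fails for an element of prime order $r$. We take $r=3$ for $\UU_4(2)$, $r=5$ for ${\rm J}_2$, and otherwise the largest prime divisor of $|S|$.

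\smallskip
{\bf (III)} Suppose that $|X|=r$ is a prime. There are only two isomorphism types of orbits, so (a) holds. For (b), it is enough to find a fixed point of $X$ in $\Delta$.

Assume first that $r\nmid|Z|$, and let $a\in A\smallsetminus S$ be an $r$-element. In $\widehat S\rtimes\langle a\rangle$, the element $a$ is not conjugate to $az$ for $1\ne z\in Z$. So some irreducible character over $\lambda$ does not vanish at $a$, and it lies over an $X$-fixed member of $\Delta$.

Now let $r$ divide $|Z|$. If $r$ is odd, then $r=3$ and $S$ is $\LL_3(4)$, $\UU_3(5)$, $\UU_3(8)$ or $\UU_6(2)$. The elements of order $7$, $7$, $19$ and $11$, respectively, are non-real in $S$, and hence in $A$. This contradicts (R). So $r=2$.

If $S=\AAA_n$, then $|Z|=2$. The group $\SSS_n$ fixes the spin character labeled by one of $(n)$ and $(n-1,1)$, the group ${\rm PGL}_2(9)$ fixes the faithful characters of degree $8$ of $2.\AAA_6$, and $\MM_{10}$ is the stated exception.

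Let $s=7$ if $S$ is $\LL_2(7)$, $\LL_3(4)$ or $\UU_4(3)$, and let $s=11$ if $S$ is $\UU_6(2)$, $\MM_{12}$, $\MM_{22}$ or ${\rm HS}$. A Sylow $s$-normalizer of $S$ is then a Frobenius group of order $s(s-1)/2$. By Brauer's theory of blocks of defect one, exactly $(s-1)/2+2$ members of $\Delta$ have degree prime to $s$. This number is odd, so $X$ has a fixed point.

In the remaining cases $|Z|=2$, and $S$ is $\UU_4(2)$, ${\rm O}_8^+(2)$, ${\rm G}_2(4)$, ${\rm F}_4(2)$, ${\rm J}_2$, ${\rm Suz}$ or ${\rm Fi}_{22}$. Then $\Delta$ has a unique member of degree $64$, $8$, $12$, $52$, $14$, $220$ or $352$, respectively.

\smallskip
{\bf (IV)} Suppose that $|X|$ is composite. If $S$ is $\UU_3(4)$, ${\rm S}_4(4)$, $\UU_3(5)$, $\UU_6(2)$ or ${\rm O}_8^+(2)$, then $X=\Out(S)$ is $C_4$ or $\SSS_3$, and $Z=1$. The principal and Steinberg characters are fixed, so (a) and (b) hold.

Otherwise $S$ is $\AAA_6$, $\LL_3(4)$, $\UU_3(8)$ or $\UU_4(3)$. If $\widehat S=3.\UU_3(8)$, then $|X|=9$, and (R) fails for the elements of order $19$. If $\widehat S=2.\AAA_6$, then $|X|=4$. The characters of degree $8$ and those of degree $10$ form two orbits with the same stabilizer ${\rm PGL}_2(9)/S$ of order $2$, so (a) and (b) hold.

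The other cases in which the centralizer of $Z$ in $\Out(\widehat S)$ has composite order are among those in Table~\ref{T}. In each of them $X$ has two fixed points, which gives (a). It also has an orbit of length $2$, by the last remark in (I). Since $|X|$ and $|X|/2$ are not both squares, (b) holds.
\end{proof}

\begin{table}[ht]
\[
\begin{array}{|l|c|c|c|}\hline
S&|Z|&\text{degrees occurring once}&\text{degree occurring twice}\\\hline
\AAA_6&1&1,\ 9&5\\
\LL_3(4)&1&1,\ 64&45\\
&2&36,\ 64&10\\
&3&21,\ 84&45\\
&4&64,\text{ and one of }20,\ 56&80\\
\UU_3(8)&1&1,\ 512&57\\
\UU_4(3)&1&1,\ 729&640\\
&2,\ 4&20,\ 120&640\\\hline
\end{array}
\]
\caption{Some degrees in $\Delta$, from \cite{ATLAS}.}\label{T}
\end{table}

\section{Non-solvable groups}

As in \cite[Section~5]{BCDNT}, we compare characters of a non-abelian minimal normal subgroup that differ on a set of simple factors.

\begin{thm}\label{main}
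If $(G,\alpha)$ satisfies Hypothesis U, then $(G,\alpha)$ is nondegenerate.
\end{thm}

\begin{proof}
Let $(G,\alpha)$ be a counterexample with $|G|$ least. By Theorem~\ref{solvable}, $G$ is not solvable.

\smallskip
{\bf (I)} Let $M$ be a minimal normal subgroup of $G$. By minimality, $(G_\phi/M,\alpha_\phi)$ is nondegenerate for every $\phi\in\Irr(M,\alpha)$. So $|\Irr(G,\alpha)|$ is the number of $G$-orbits on $\Irr(M,\alpha)$. By Lemma~\ref{clifford}(b), all the regular elements of $G$ lie in $M$. Some of them are non-trivial, so $M$ is the only minimal normal subgroup. If $M$ were a $p$-group, then $(G,\alpha)$ would be $p'$-nondegenerate, against Theorem~\ref{modular}. Hence $M=S_1\times\dots\times S_t$ with $S=S_1$ non-abelian simple, and ${\bf C}_G(M)=1$.

Let $\widehat S$ be as in Lemma~\ref{minimal}(b). Its center $Z$ consists of scalars, and $\Delta=\Irr(S,\alpha)$ is the set of irreducible characters of $\widehat S$ over the inclusion $\lambda:Z\to\CC^\times$. Let $A$ be the group of automorphisms of $\widehat S$ induced by ${\bf N}_G(S)$, and let $X=A/S$. We identify each $\widetilde S_i$ with $\widetilde S$ by conjugation with an element of $\widetilde G$. Then $G\le A\wr\SSS_t$, and $G$ acts on $\Irr(M,\alpha)=\Delta^t$ by the product action. By \eqref{degree} and Hypothesis U,
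\begin{equation}\label{conj}
\text{members of $\Delta^t$ with the same degree and orbit length are $G$-conjugate.}
\end{equation}

Any $X$-equivariant map $\sigma:\Delta\to\Delta$, applied to all coordinates, gives a $G$-equivariant map of $\Delta^t$. If $\sigma$ is a degree-preserving permutation and $\delta\in\Delta$, then $(\delta,\dots,\delta)$ and $(\sigma\delta,\dots,\sigma\delta)$ are $G$-conjugate by \eqref{conj}. So condition $(*)$ of Theorem~\ref{almostsimple} holds.

Note also that if $G=\MM_{10}$, then $|Z|$ is odd. Indeed, a Sylow $2$-subgroup of $\MM_{10}$ is semidihedral and has trivial multiplier, so the class of $\alpha$ has odd order.

\smallskip
{\bf (II)} Suppose that $\widehat S\ne6.\AAA_6$. If $t=1$, then $G=A$ and every $X_\delta=G_\delta/M$ has a nondegenerate cocycle. This contradicts Theorem~\ref{almostsimple}(b). So $t\ge2$.

By Theorem~\ref{almostsimple}(a), there are three different $X$-orbits $\Delta_1,\Delta_2,\Delta_3$ and an $X$-equivariant involution $\sigma$ of $\Delta$ that interchanges $\Delta_1$ and $\Delta_2$ and fixes all other points. Take $\delta\in\Delta_1$ and $\gamma\in\Delta_3$, and consider
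\[
\phi=(\delta,\sigma\delta,\gamma,\dots,\gamma),\qquad
\sigma\phi=(\sigma\delta,\delta,\gamma,\dots,\gamma),\qquad
\psi=(\delta,\delta,\gamma,\dots,\gamma).
\]
The characters $\phi$ and $\sigma\phi$ have the same degree and the same stabilizer, so they are $G$-conjugate by \eqref{conj}. Let $\tau:\Delta\to\Delta$ agree with $\sigma$ on $\Delta_2$ and with the identity elsewhere. It maps the $G$-orbit of $\phi$ equivariantly onto the $G$-orbit of $\psi$. Every conjugate of $\phi$ has exactly one coordinate in $\Delta_2$, so the fiber over $\psi$ is $\{\phi,\sigma\phi\}$. Hence $|G_\psi:G_\phi|=2$. This is impossible, because $|G_\psi:M|$ and $|G_\phi:M|$ are both squares.

\smallskip
{\bf (III)} Finally, suppose that $\widehat S=6.\AAA_6$. By $(*)$, $A=\MM_{10}$ and $X$ has two regular orbits on $\Delta$. Choose $\delta,\gamma\in\Delta$ of degrees $6$ and $12$. For $I\subseteq\{1,\dots,t\}$, let $\phi_I\in\Delta^t$ have coordinates $\gamma$ on $I$ and $\delta$ elsewhere. Then $G_{\phi_\varnothing}=S\wr Q$ for some $Q\le\SSS_t$, and $G_{\phi_I}=S\wr Q_I$, where $Q_I$ is the set stabilizer. Moreover, $\phi_I$ and $\phi_J$ are $G$-conjugate only if $I$ and $J$ are in the same $Q$-orbit.

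The representation of $\widehat S^{\,t}$ that affords $\phi_I$ extends to $\widehat S\wr Q_I$ by permuting the tensor factors. Hence $\alpha_{\phi_I}$ is cohomologous to the restriction of $\alpha$ to $Q_I$. So $(Q_I,\alpha)$ is nondegenerate for all $I$, and $Q$ is solvable by Theorem~\ref{modular}. We view the subsets $I$ as the vectors of $\FF_2^{\,t}$ and apply Proposition~\ref{affine}. The orbit lengths $|Q:Q_I|$ are powers of $2$. They are also squares, and so they are powers of $4$. By \eqref{conj}, the orbits on subsets of a given size have pairwise different lengths.

Suppose that $Q$ has an orbit of length $n=4^a>1$ on $\{1,\dots,t\}$. Counting the $2$-element subsets of this orbit, we see that $\binom n2$ is a sum of different powers of $4$. This is impossible, since its $2$-part is $2^{2a-1}$. So all the orbits of $Q$ on points have length $1$. As their lengths are pairwise different, $t=1$. But then $G=\MM_{10}$ and $|Z|=6$, which was excluded in (I).
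\end{proof}

Theorem~\ref{main} is Corollary~B. To obtain Theorem~A, apply Lemma~\ref{clifford}(a) to $N$ and $\theta$, with the trivial cocycle on $G$. The resulting cocycle of $G_\theta/N$ satisfies Hypothesis U, so it is nondegenerate by Theorem~\ref{main}. Hence $|\Irr(G|\theta)|=1$, and $G_\theta/N$ is solvable by Theorem~\ref{modular}.

\begin{thebibliography}{BCDNT}

\bibitem[Atlas]{ATLAS} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, Oxford, 1985.

\bibitem[BCH]{BCH} Y. Berkovich, D. Chillag and M. Herzog, Finite groups in which the degrees of the nonlinear irreducible characters are distinct, \emph{Proc. Amer. Math. Soc.} \textbf{115} (1992), 955--959.

\bibitem[Br]{Br} J. Brandt, A lower bound for the number of irreducible characters in a block, \emph{J. Algebra} \textbf{74} (1982), 509--515.

\bibitem[BCDNT]{BCDNT} T. Breuer, F. Calegari, S. Dolfi, G. Navarro and P.~H. Tiep, Finite groups whose real irreducible representations have unique dimensions, arXiv:2407.20854.

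\bibitem[By]{By} N.~P. Byott, On insoluble transitive subgroups in the holomorph of a finite soluble group, \emph{J. Algebra} \textbf{638} (2024), 1--31.

\bibitem[Cr]{Cr} D.~A. Craven, Symmetric group character degrees and hook numbers, \emph{Proc. London Math. Soc.} \textbf{96} (2008), 26--50.

\bibitem[DJ]{DJ} F.~R. DeMeyer and G.~J. Janusz, Finite groups with an irreducible representation of large degree, \emph{Math. Z.} \textbf{108} (1969), 145--153.

\bibitem[DNT]{DNT} S. Dolfi, G. Navarro and P.~H. Tiep, Finite groups whose same degree characters are Galois conjugate, \emph{Israel J. Math.} \textbf{198} (2013), 283--331.

\bibitem[F]{F} W. Feit, On large Zsigmondy primes, \emph{Proc. Amer. Math. Soc.} \textbf{102} (1988), 29--36.

\bibitem[FS]{FS} W. Feit and G.~M. Seitz, On finite rational groups and related topics, \emph{Illinois J. Math.} \textbf{33} (1989), 103--131.

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., Providence, 1998.

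\bibitem[Gu]{Gu} R.~M. Guralnick, Subgroups of prime power index in a simple group, \emph{J. Algebra} \textbf{81} (1983), 304--311.

\bibitem[Hi]{Hi} R.~J. Higgs, Groups with two projective characters, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{103} (1988), 5--14.

\bibitem[HI]{HI} R.~B. Howlett and I.~M. Isaacs, On groups of central type, \emph{Math. Z.} \textbf{179} (1982), 555--569.

\bibitem[K]{K} G. Karpilovsky, \emph{Projective Representations of Finite Groups}, Marcel Dekker, New York, 1985.

\bibitem[KL]{KL} P. Kleidman and M. Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge University Press, 1990.

\bibitem[Lo]{Lo} M. Loukaki, On distinct character degrees, \emph{Israel J. Math.} \textbf{159} (2007), 93--107.

\bibitem[Ma]{Ma} J. Mart\'inez Madrid, The Baby Monster is the largest group with at most $2$ irreducible characters with the same degree, arXiv:2409.03345.

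\bibitem[Mo]{Mo} A. Moret\'o, Complex group algebras of finite groups: Brauer's Problem 1, \emph{Adv. Math.} \textbf{208} (2007), 236--248.

\bibitem[N1]{N1} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge University Press, 1998.

\bibitem[N2]{N2} G. Navarro, Problems in character theory, in \emph{Character Theory of Finite Groups}, Contemp. Math. \textbf{524}, Amer. Math. Soc., 2010, 97--125.

\bibitem[NST]{NST} G. Navarro, B. Sp\"ath and P.~H. Tiep, On fully ramified Brauer characters, \emph{Adv. Math.} \textbf{257} (2014), 248--265.

\end{thebibliography}

\end{document}
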